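# Random clique complexes are wedges of spheres: the integral homology threshold in the multi-parameter model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp threshold for the vanishing of integral homology, in every fixed degree, in the Costa–Farber multi-parameter random simplicial complex. In the critical window the homology is free and its rank is asymptotically Poisson. As a consequence we prove Kahle's bouquet-of-spheres conjecture. For each $k\ge3$ we determine exactly the range of $p$ in which the random clique complex is homotopy equivalent to a wedge of $k$-spheres with high probability.

## 1. Introduction

### The model

Let $V=\{1,\dots,n\}$, and let $p_0,p_1,\ldots\in[0,1]$ be parameters that may depend on $n$. For each nonempty $\alpha\subseteq V$ take an independent coin $\xi_\alpha\in\{0,1\}$ with $\mathbb P(\xi_\alpha=1)=p_{|\alpha|-1}$. The multi-parameter complex of Costa and Farber [CF1] is
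$$X=\{\gamma\subseteq V:\ \xi_\alpha=1\text{ for all nonempty }\alpha\subseteq\gamma\}.$$
The parameters $(1,p,1,1,\dots)$ give the clique complex $X(n,p)$ of the random graph $G(n,p)$. The parameters $(1,\dots,1,p,0,\dots)$ give the Linial–Meshulam–Wallach complex $Y_d(n,p)$.

A $k$-face has $k+1$ vertices. Complexes contain the empty face, chain complexes are augmented, and coefficients are in $\mathbb Z$ unless stated otherwise. A complex is *$j$-acyclic* if $\tilde H_i=0$ for $-1\le i\le j$. Thus $(-1)$-acyclic means having a vertex. We write $X[U]$ for an induced subcomplex, and "whp" for "with probability tending to 1".

### Previous results

Kahle [K1] proved that $X(n,p)$ is whp $k$-connected if $np^{2k+1}\ge(2k+1+\varepsilon)\log n$. In [K2] he used Garland's spectral method to show that *rational* homology in degree $k$ vanishes much earlier, at the sharp threshold $np^{k+1}=(k/2+1)\log n$. That method does not detect torsion. DeMarco, Hamm and Kahn [DHK] obtained the same threshold for $k=1$ with $\mathbb Z/2$ coefficients. To my knowledge, even the exponent $1/(k+1)$ was not known over $\mathbb Z$ for any $k\ge1$, or over a finite field for any $k\ge2$.

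Kahle's **bouquet-of-spheres conjecture** [K3, Conjecture 5.2] states that for $k\ge3$ and $n^{-1/k+\varepsilon}\le p\le n^{-1/(k+1)-\varepsilon}$, the complex $X(n,p)$ is whp homotopy equivalent to a wedge of $k$-spheres. Malen [M] showed that it collapses to dimension $k$ in this range. Newman [N] extended this to $p=o(n^{-1/(k+1)})$. The missing step was the vanishing of integral homology below degree $k$.

In the multi-parameter model, Fowler [F] found the vanishing threshold over $\mathbb Q$ and posed the integral version as his Open Problem 2. The integral threshold was known for $Y_d(n,p)$, up to a constant factor by Hoffman, Kahle and Paquette [HKP], and sharply by Łuczak and Peled [ŁP] and Newman and Paquette [NP]. Those proofs use the complete $(d-1)$-skeleton and the independence of the $d$-faces.

### New results

By a wedge of spheres we mean a wedge of at least one sphere.

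**Theorem A.** *Fix $k\ge3$. The complex $X(n,p)$ is whp homotopy equivalent to a wedge of $k$-spheres if and only if*
$$np^k-\tfrac{k+1}2\log n-\tfrac{k-1}2\log\log n\to\infty\qquad\text{and}\qquad np^{k+1}\to0. \tag{1}$$
*In particular, the bouquet-of-spheres conjecture is true.*

This follows from a theorem about the general model. Say that a vertex $u\notin\sigma$ *extends* $\sigma$ if $\xi_{\alpha\cup u}=1$ for all $\alpha\subseteq\sigma$. Put
$$q_s=\prod_{i=0}^s p_i^{\binom si},\qquad d_s=nq_s,\qquad F_s=d_0d_1\cdots d_{s-1}\quad(F_0=1).$$
Here $q_s$ is the probability that a given vertex extends a given $s$-set, so $d_0\ge d_1\ge\cdots$. The expected number of faces with $s$ vertices is at most $F_s/s!$, and is asymptotic to it. Let $N_k$ be the number of maximal $k$-faces, that is, those lying in no $(k+1)$-face. Set
$$\mu_k=\frac{F_{k+1}\,e^{-d_{k+1}}}{(k+1)!}.$$

**Theorem B.** *Fix $k\ge1$ and $a>0$, and suppose $d_k\ge n^a$.*

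1. *Whp $X$ is $(k-1)$-acyclic, and $H_k(X;\mathbb Z)=0$ if and only if $N_k=0$. Moreover,*
$$\mathbb P\big(H_k(X;\mathbb Z)=0\big)=e^{-\mu_k}+o(1).$$
2. *Suppose $d_{k+1}\ge(1+\delta)\log F_k$ for a fixed $\delta>0$. Then whp $H_k(X;\mathbb Z)\cong\mathbb Z^{N_k}$. If also $k\ge2$, then whp $X$ is simply connected.*
3. *If $\mu_k\to\mu<\infty$, then part 2 applies, and $N_k$ converges in law to a Poisson variable of mean $\mu$.*

**Corollary C.** *Fix $k\ge1$. Suppose $np^{k+1}$ is bounded away from zero and*
$$np^{k+1}=(\tfrac k2+1)\log n+\tfrac k2\log\log n+c_n,\qquad c_n\to c\in[-\infty,\infty].$$
*Then*
$$\mathbb P\big(H_k(X(n,p);\mathbb Z)=0\big)\to\exp\left(-\frac{(k/2+1)^{k/2}}{(k+1)!}\,e^{-c}\right).$$
*For $k\ge2$, the probability that $X(n,p)$ is $k$-connected has the same limit.*

Now let $p_i=n^{-\alpha_i}$ with fixed $\alpha_i\ge 0$, and put $\psi_s=\sum_i\binom si\alpha_i$. Costa and Farber [CF2] call $k$ the *critical dimension* if $\psi_k<1<\psi_{k+1}$. The next statement solves Fowler's problem.

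**Corollary D.** *If $k\ge1$ and $\psi_k<1$, then whp $X$ is $(k-1)$-acyclic over $\mathbb Z$, and is $(k-1)$-connected if $k\ge3$. If $k$ is the critical dimension, then whp it is the first degree with nonzero reduced integral homology and, for $k\ge3$, the first degree with a nonzero homotopy group.*

### The idea

We add vertices rather than faces. A new vertex cones off a random subcomplex $L$ of the existing complex $Y$. We expose $L$ in two rounds.

By induction on the degree, the first round is sufficiently acyclic to give generators $w(\sigma)$ of $H_k(Y)$, one for each $k$-face $\sigma$. They have the property that *the whole cycle $w(\sigma)$ lies in $L$ as soon as the second round selects the single face $\sigma$*. The size of $w(\sigma)$ is irrelevant. Over any field, each new vertex therefore kills a definite fraction of the remaining homology in expectation.

A matroid packing argument multiplies this fraction by an arbitrarily large constant. This gives the sharp threshold. It also allows a union bound over primes, as in [HKP].

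## 2. Local generators for homology

Fix $k\ge0$ in Sections 2 and 3. The first lemma is the classical acyclic carrier construction.

**Lemma 1.** *Let $Y$ be a complex. For each $\tau\in Y$ with $|\tau|\le k+1$, let $K_\tau$ be a subcomplex containing $\tau$, with $K_\rho\subseteq K_\tau$ whenever $\rho\subseteq\tau$. Suppose $K_\tau$ is $(k-1)$-acyclic whenever $|\tau|\le k$.*

*Then $Y$ is $(k-1)$-acyclic. Moreover, there is a homomorphism $w:C_k(Y)\to Z_k(Y)$ that fixes every cycle and satisfies $w(\sigma)\in Z_k(K_\sigma)$ for every $k$-face $\sigma$.*

*Proof.* For $|\tau|\le k$ we choose chains $c(\tau)\in C_{|\tau|}(K_\tau)$, extended linearly, with
$$\partial c(\tau)=\tau-c(\partial\tau).$$
We do so by induction on $|\tau|$, starting with the empty face. The right side is supported in $K_\tau$, and the identity in the previous dimension shows that it is a cycle. Its degree is at most $k-1$, so it bounds in $K_\tau$.

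Every cycle $z$ of degree at most $k-1$ now equals $\partial c(z)$. The map $w(\sigma)=\sigma-c(\partial\sigma)$ has the required properties. ∎

Let $Y$ be a complex on a ground set $U$. A *marking* $\zeta$ declares each nonempty subset of $U$ marked or unmarked. For $\gamma\subseteq U$, let $\Delta(\gamma)$ be the union of the unmarked subsets of $\gamma$. For $\tau\in Y$ define
$$K_\tau^\zeta=\{\gamma\in Y:\Delta(\gamma)\subseteq\tau\},\qquad M_\tau^\zeta=\{\beta\subseteq U\setminus\tau:\ \beta\cup\tau\in K_\tau^\zeta\}.$$
Write $Y^\zeta=K_\emptyset^\zeta=M_\emptyset^\zeta$. This complex consists of the faces all of whose nonempty subsets are marked.

If $P$ is a set of $k$-faces of $Y$, let $Y\setminus P$ be the subcomplex of faces containing no member of $P$. Call $\zeta$ *good for $(Y,P)$* if

- **(G1)** $M^\zeta_\rho$ is $(k-1-|\rho|)$-acyclic for every $\rho\in Y$ with $|\rho|\le k$;
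- **(G2)** $\Delta(\sigma)=\sigma$ for every $\sigma\in P$.

**Lemma 2.** *Suppose $\zeta$ is good for $(Y,P)$, and put $Y^\circ=Y\setminus P$. Then $Y^\circ$ is $(k-1)$-acyclic. There is a homomorphism $w:C_k(Y^\circ)\to Z_k(Y^\circ)$ fixing every cycle, such that each $w(\sigma)$ is supported in $K_\sigma^\zeta$.*

*Proof.* Let $\tau\in Y$ with $|\tau|\le k$. By (G2), $K_\tau^\zeta\subseteq Y^\circ$. We show that $K_\tau^\zeta$ is $(k-1)$-acyclic.

Since $\Delta$ is monotone, the conditions $|\Delta(\gamma)|\le j$ filter $K_\tau^\zeta$ by subcomplexes. The $j$th quotient chain complex is a direct sum over the sets $\rho\subseteq\tau$ of size $j$. The summand for $\rho$ is spanned by the faces with $\Delta(\gamma)=\rho$.

This summand is zero unless $\Delta(\rho)=\rho$. If $\Delta(\rho)=\rho$, its faces are exactly the sets $\rho\cup\beta$ with $\beta\in M_\rho^\zeta$. It is then isomorphic to the augmented chain complex of $M_\rho^\zeta$, shifted up by $|\rho|$. By (G1) it has no homology in degrees at most $k-1$. The long exact sequences of the filtration give the same for $K_\tau^\zeta$.

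Now apply Lemma 1 to $Y^\circ$, with the subcomplexes $K_\tau^\zeta\cap Y^\circ$. ∎

## 3. Random cones kill homology

Let $t$ and $D$ be positive integers with
$$\int_0^1(1-x^{k+1})^D\,dx\le\frac1t. \tag{2}$$
For every $t$, this holds for all large $D$.

We use Edmonds' base packing theorem [E]: a matroid on a finite set $E$ with rank function $r$ has $t$ disjoint bases if and only if $|E\setminus A|\ge t\,(r(E)-r(A))$ for every $A\subseteq E$. The random ordering in the next proof is a device familiar from the Caro–Wei bound and from bounds on locally recoverable codes [TB].

**Lemma 3.** *Suppose every $k$-face of $Y$ lies in at least $D$ faces of dimension $k+1$. Let $W$ be a vector space over any field. Let $\phi:C_k(Y)\to W$ be a homomorphism that vanishes on boundaries and whose image spans $W$. Then there are $t$ disjoint sets of $k$-faces, each mapped bijectively by $\phi$ onto a basis of $W$.*

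*Proof.* Consider the matroid represented by $\phi$ on the set $E$ of $k$-faces, each with a fixed orientation. Fix $A\subseteq E$. Give the $k$-faces independent uniform times in $[0,1]$. Let $A'$ consist of those $\sigma\in E\setminus A$ that are not the latest $k$-face of any $(k+1)$-face.

If $\sigma$ is the latest $k$-face of some $(k+1)$-face, then $\phi(\sigma)$ is a signed sum of images of earlier faces. By induction on time, $\phi(A\cup A')$ spans $W$. Hence $r(E)-r(A)\le|A'|$.

Distinct $(k+1)$-faces containing $\sigma$ have no other $k$-face in common. Conditioning on the time of $\sigma$ and using (2) gives $\mathbb P(\sigma\in A')\le1/t$. Thus $r(E)-r(A)\le|E\setminus A|/t$, and Edmonds' theorem applies. ∎

For $0<h\le1$, a *random $h$-marking* marks each nonempty set $\alpha$ independently with probability $h\,p_{|\alpha|}$. A marking *selects* a set if it marks all its nonempty subsets. Fix $0<\eta<1$ and put
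$$\pi=\prod_{i=1}^{k+1}(\eta p_i)^{\binom{k+1}i},\qquad \kappa=\min\left\{\frac{t\pi}2,\ \big(2t(k+1)\big)^{-k-1}\right\}. \tag{3}$$
A random $\eta$-marking selects a given $(k+1)$-set with probability $\pi$.

**Lemma 4.** *Let $W$ be a vector space of dimension $b$. Let $E$ be a family of $(k+1)$-sets with a map $\phi:E\to W$. Suppose $E$ is the disjoint union of $t$ families, each mapped bijectively onto a basis. Then the images of the members selected by a random $\eta$-marking span a subspace of expected dimension at least $\kappa b$.*

*Proof.* One basis alone gives expected dimension at least $\pi b$. So we may assume $\pi<(2t(k+1))^{-k-1}$.

Let $\zeta$ be the marking. Call $\sigma\in E$ *touched* if, for some $x\in\sigma$, all subsets of $\sigma$ containing $x$ are marked. Since $\binom k{i-1}\ge\binom{k+1}i/(k+1)$, this has probability at most
$$(k+1)\prod_{i=1}^{k+1}(\eta p_i)^{\binom k{i-1}}\le(k+1)\,\pi^{1/(k+1)}\le\frac1{2t}.$$
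Let $T$ be the set of touched members, so $\mathbb E|T|\le b/2$. Let $\overline T=\{\sigma\in E:\phi(\sigma)\in\operatorname{span}\phi(T)\}$. Each of the $t$ bases has at most $|T|$ members in $\overline T$. Therefore $\mathbb E|E\setminus\overline T|\ge tb/2$.

Call a selected member *essential* if its image is outside the span of the images of the other selected members. The essential members have linearly independent images.

Fix $\sigma\in E$, and obtain $\zeta^\sigma$ from $\zeta$ by marking all nonempty subsets of $\sigma$. Then $\zeta^\sigma$ has the law of $\zeta$ conditioned on selecting $\sigma$. Any $\sigma'\ne\sigma$ selected by $\zeta^\sigma$ is touched under $\zeta$, as one sees by taking $x\in\sigma'\setminus\sigma$. So if $\sigma\notin\overline T$, then $\sigma$ is essential for $\zeta^\sigma$. Hence
$$\mathbb P(\sigma\text{ is selected and essential})\ge\pi\,\mathbb P(\sigma\notin\overline T).$$
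The sum over $\sigma\in E$ is at least $\pi tb/2$. ∎

**Lemma 5.** *Let $Y$ be a complex on $U$, let $P$ be a set of $k$-faces, and put $Y^\circ=Y\setminus P$. Suppose that*

- *(a) every $k$-face of $Y^\circ$ lies in at least $D$ faces of $Y^\circ$ of dimension $k+1$;*
- *(b) a random $(1-\eta)$-marking is good for $(Y,P)$ with probability at least $1/2$.*

*Let $\zeta_1,\dots,\zeta_{2m}$ be independent random $1$-markings, where $|U|+2m\le n$. Form $\widehat Y$ from $Y$ by attaching a cone with a new apex over each $Y^{\zeta_j}$. Then the map $\tilde H_k(Y^\circ)\to\tilde H_k(\widehat Y)$ is zero except with probability $O_k(n^{2k+2}e^{-m\kappa/2})$.*

*Proof.* Let $G=\tilde H_k(Y^\circ)$, and let $R_j\le G$ be the image of $\tilde H_k(Y^\circ\cap Y^{\zeta_j})$. These subgroups are independent and identically distributed. The $j$th cone kills $R_j$.

*One field.* Fix a field $\mathbb F$ and put
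$$W_j=\big(G/(R_1+\dots+R_j)\big)\otimes\mathbb F.$$
Condition on $\zeta_1,\dots,\zeta_j$. Take a random $(1-\eta)$-marking $\zeta'$ and an independent random $\eta$-marking $\zeta''$. Their union marks $\alpha$ with probability at most $p_{|\alpha|}$, independently for different $\alpha$. We may therefore couple them with $\zeta_{j+1}$ so that $\zeta_{j+1}$ marks every set marked by either one.

Condition also on $\zeta'$, and suppose it is good. Take $w$ from Lemma 2, and let $\phi:C_k(Y^\circ)\to W_j$ be $w$ followed by the natural map. Since $w$ fixes cycles, $\phi$ vanishes on boundaries and its image spans $W_j$.

If $\zeta''$ selects $\sigma$, then
$$K_\sigma^{\zeta'}\subseteq Y^{\zeta_{j+1}},$$
because every nonempty subset of a face of $K_\sigma^{\zeta'}$ is either marked by $\zeta'$ or contained in $\sigma$. In that case the class of $w(\sigma)$ lies in $R_{j+1}$, so $\phi(\sigma)$ maps to zero in $W_{j+1}$. Lemma 3 (for $Y^\circ$), Lemma 4 and hypothesis (b) now give
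$$\mathbb E[\dim W_{j+1}\mid\zeta_1,\dots,\zeta_j]\le(1-\kappa/2)\dim W_j.$$
Since $\dim W_0\le n^{k+1}$, we obtain, for every field,
$$\mathbb P(W_m\ne0)\le n^{k+1}e^{-m\kappa/2}. \tag{4}$$

*The integers.* We first recall a standard bound. For any complex on at most $n$ vertices, the torsion subgroup of $\tilde H_k$ is that of $\operatorname{coker}\partial_{k+1}$. Its order is the greatest common divisor of the $r\times r$ minors of $\partial_{k+1}$, where $r\le n^{k+1}$ is the rank. By Hadamard's inequality, this order is at most $(k+2)^{n^{k+1}/2}$.

Let $G_1$ be the image of $G$ in the homology of the complex with the first $m$ cones attached. By (4) with $\mathbb F=\mathbb Q$, the group $G_1$ is finite except with probability at most $n^{k+1}e^{-m\kappa/2}$. Condition on the first $m$ markings, and suppose $G_1$ is finite. By the torsion bound, $|G_1|$ has $O_k(n^{k+1})$ prime divisors.

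For each such prime $\ell$, apply (4) over $\mathbb F_\ell$ to the last $m$ markings. Except with probability $O_k(n^{2k+2}e^{-m\kappa/2})$, all these primes satisfy
$$G=\ell G+R_{m+1}+\dots+R_{2m}.$$
The image $G_2$ of $G$ in $\tilde H_k(\widehat Y)$ is then a quotient of $G_1$ with $G_2=\ell G_2$ for every prime $\ell$ dividing $|G_1|$. Hence $G_2=0$. ∎

## 4. The main estimate

**Proposition 6.** *Fix $k\ge0$, $a,\varepsilon\in(0,1)$ and $C>0$. Suppose $d_k\ge n^a$ and $\lambda:=d_{k+1}\ge a\log n$. Put*
$$\mathcal E=F_ke^{-(1-\varepsilon)\lambda}+F_{k+1}e^{-2(1-\varepsilon)\lambda}+n^{-C}.$$

- *(a) Except with probability $O(\mathcal E)$, the complex $X$ is $(k-1)$-acyclic, satisfies $\tilde H_k(X)\cong\mathbb Z^{N_k}$, and is simply connected if $k\ge2$.*
- *(b) The probability that $X$ is not $k$-acyclic is $O(F_{k+1}e^{-(1-\varepsilon)\lambda}+n^{-C})$.*

*The implied constants depend only on $k,a,\varepsilon,C$.*

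*Proof.* Part (a) implies part (b), because $F_k\le F_{k+1}$ and
$$\mathbb EN_k\le\frac{F_{k+1}}{(k+1)!}(1-\lambda/n)^{n-k-1}\le e^{k+1}\mu_k. \tag{5}$$
Part (b) also holds for $k=-1$ without any hypotheses, since $X$ has no vertex with probability at most $e^{-d_0}$. We prove (a) by induction, assuming (b) in all smaller degrees. We may assume throughout that $n$ is large.

**Reduction to $p_0=1$.** By Chernoff's inequality, the number $n'$ of vertices of $X$ lies in $[(1-\varepsilon/2)d_0,\,2d_0]$ except with probability $e^{-\Omega(n^a)}$. Conditioned on its vertex set, $X$ is a multi-parameter complex on $n'$ vertices with $p_0=1$. Each $d_s$ is multiplied by $n'/d_0$. The case $p_0=1$, with constants $a/2$, $\varepsilon/2$ and $C/a$, then gives the result. So assume $p_0=1$.

**Set-up.** Choose $\eta\in(0,1/2)$ with
$$(1-2\eta)(1-\eta)^{2^k}\ge1-\varepsilon/2. \tag{6}$$
Next choose an integer
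$$t\ge\frac{4(2k+5)(C+2k+2)}{a\,\eta^{2^{k+1}}},$$
and then choose $D$ satisfying (2).

Let $m=\lfloor\eta n/(2k+4)\rfloor$. Fix disjoint blocks $B_1,\dots,B_{k+2}\subseteq V$ of size $2m$. Let $U_0$ be the set of remaining vertices, so $|U_0|\ge(1-\eta)n$.

Call a $k$-face of $X$ *poor* if at most $D$ vertices of $U_0$ extend it. Let $P$ be the set of poor faces, and let $X^\circ=X\setminus P$. For $I\subseteq\{1,\dots,k+2\}$ put
$$U_I=U_0\cup\bigcup_{i\in I}B_i,\qquad Y_I=X[U_I],\qquad Y_I^\circ=X^\circ[U_I].$$
Since $U_0\subseteq U_I$, the complex $Y_I$ determines both $P\cap Y_I$ and $Y_I^\circ$.

**Step 1: poor faces are separated.** Write $q=q_{k+1}=\lambda/n$ and $\theta=q/q_k=\lambda/d_k$. The vertices outside a given $k$-face extend it independently, each with probability $q$. The binomial lower tail gives
$$\mathbb E|P|=O\big(F_{k+1}\lambda^De^{-(1-2\eta)\lambda}\big). \tag{7}$$
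We claim that the following holds except with probability $O(\mathcal E)$.

> **(S)** No $(k+1)$-face contains two poor faces. Every $k$-face that is not poor lies in at most one $(k+1)$-face containing a poor face.

If $\lambda\ge\log^2n$, then (7) shows that $P$ is empty except with probability $O(n^{-C})$. Suppose instead that $\lambda<\log^2n$, so $\theta\le n^{-a}\log^2n$.

For distinct $(k+1)$-sets $\sigma_1,\sigma_2$ and a vertex $u$ outside their union,
$$\mathbb P(u\text{ extends both})=q^2/q_{|\sigma_1\cap\sigma_2|}\le q\theta. \tag{8}$$
If (S) fails, then two distinct poor faces lie in a configuration consisting of either one $(k+1)$-face or two $(k+1)$-faces that share a $k$-face. The expected number of these configurations, ignoring poorness, is $O(F_{k+1}\lambda^2)$.

Condition on the presence of one configuration, and fix two of its $k$-faces. By (8), the vertices of $U_0$ outside the configuration independently extend at least one of the two, each with probability between $(2-\theta)q$ and $2q$. If both faces are poor, at most $2D$ vertices do so. This has probability $O(\lambda^{2D}e^{-2(1-2\eta)\lambda})$. Since $2\eta\le\varepsilon/2$, property (S) fails with probability $O(F_{k+1}e^{-2(1-\varepsilon)\lambda})$, as claimed.

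When (S) holds, every $Y_I^\circ$ satisfies hypothesis (a) of Lemma 5. Indeed, each of its $k$-faces is extended by at least $D+1$ vertices of $U_0$, and at most one of the resulting faces is deleted.

**Step 2: markings are good.** Fix $U$ with $U_0\subseteq U\subseteq V$, and let $Y=X[U]$. Let $\zeta$ be a random $h$-marking of $U$ independent of $Y$, where $h\in\{1-\eta,1\}$. We claim that
$$\mathbb P\big(\zeta\text{ is not good for }(Y,P\cap Y)\big)=O(\mathcal E), \tag{9}$$
where the probability is over both $Y$ and $\zeta$.

First consider (G2). If $\Delta(\sigma)\ne\sigma$ for a $(k+1)$-set $\sigma$, then for some $x\in\sigma$ all subsets of $\sigma$ containing $x$ are marked. This has probability at most
$$(k+1)\prod_{i=1}^{k+1}p_i^{\binom k{i-1}}=(k+1)\theta.$$
Since $F_{k+1}\theta=F_k\lambda$, estimate (7) shows that (G2) fails with probability $O(F_ke^{-(1-\varepsilon)\lambda})$.

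For (G1), fix $\rho\subseteq U$ with $|\rho|=r\le k$, and condition on $\rho\in X$. Regard $\zeta$ as $0/1$-valued. Then $M_\rho^\zeta$ is itself a multi-parameter complex on the ground set $U\setminus\rho$, of size $n'\ge(1-2\eta)n$. Its independent coins are
$$\xi'_\alpha=\prod_{\omega\subseteq\rho}\xi_{\alpha\cup\omega}\,\zeta_{\alpha\cup\omega}.$$
By Pascal's rule, its parameters satisfy
$$d_s'=n'\prod_{i=0}^{s+r}(h\,p_ip_{i+1})^{\binom{s+r}i}=\frac{n'}n\,h^{2^{s+r}}\,d_{s+r+1}.$$
Put $k'=k-1-r$. By (6), $d'_{k'+1}\ge(1-\varepsilon/2)\lambda$. If $k'\ge0$, then also $d'_{k'}\ge d_k/2$. Finally,
$$F'_{k'+1}\le d_{r+1}\cdots d_k\le d_r\cdots d_{k-1}=F_k/F_r.$$
Apply part (b) in degree $k'$, with constants $a/2$, $\varepsilon/2$ and $C+k$. The conditional probability that $M_\rho^\zeta$ is not $k'$-acyclic is
$$O\big((F_k/F_r)\,e^{-(1-\varepsilon)\lambda}+n^{-C-k}\big).$$
The expected number of faces with $r$ vertices is at most $F_r\le n^k$. Summing over $\rho$ proves (9).

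By (9) and Markov's inequality, except with probability $O(\mathcal E)$ all $2^{k+2}$ pairs $(Y_I,P\cap Y_I)$ satisfy hypothesis (b) of Lemma 5. Each of them then has a good marking. By Lemma 2,
$$\text{every }Y_I^\circ\text{ is }(k-1)\text{-acyclic}. \tag{10}$$

**Step 3: cycles avoiding a block are boundaries.** Fix $i$, and let $I=\{1,\dots,k+2\}\setminus\{i\}$. The hypotheses of Lemma 5 for $(Y_I,P\cap Y_I)$ depend only on $Y_I$. By Steps 1 and 2 they hold except with probability $O(\mathcal E)$. Condition on a value of $Y_I$ for which they hold.

Each $v\in B_i$ defines a marking of $U_I$ by $\zeta^v_\alpha=\xi_{\alpha\cup v}$. These are $2m$ independent random $1$-markings, independent of $Y_I$. Since $p_0=1$, the complex $X$ contains the cone with apex $v$ over $Y_I^{\zeta^v}$.

In (3) we have $\pi=\eta^{2^{k+1}-1}\lambda/n$. Also $m\ge\eta n/(2k+5)$. The choice of $t$ gives $m\kappa/2\ge(C+2k+2)\log n$ for large $n$. So the failure probability in Lemma 5 is $O(n^{-C})$.

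Taking a union bound over $i$, we find that except with probability $O(\mathcal E)$,
$$\text{every }k\text{-cycle of }X^\circ\text{ that avoids some block is a boundary in }X. \tag{11}$$

**Step 4: the homology of $X$.** Assume (S), (10) and (11). For $\tau\in X^\circ$, let $I(\tau)=\{i:\tau\cap B_i\ne\emptyset\}$. By (10), Lemma 1 applies to $X^\circ$ with $K_\tau=Y^\circ_{I(\tau)}$.

Every $k$-cycle $z$ of $X^\circ$ equals $w(z)$, so it is an integer combination of the cycles $w(\sigma)$. A $k$-face meets at most $k+1$ of the $k+2$ blocks, so each $w(\sigma)$ avoids a block. By (11), the map $\tilde H_k(X^\circ)\to\tilde H_k(X)$ is zero.

The complex $X^\circ$ is $(k-1)$-acyclic by (10). So is $X$, which contains $X^\circ$ and has the same $(k-1)$-skeleton. The exact sequence of the pair now gives
$$\tilde H_k(X)\cong H_k(X,X^\circ).$$
We have $C_{k-1}(X,X^\circ)=0$ and $C_k(X,X^\circ)=\mathbb Z^P$. By (S), the relative boundary of a $(k+1)$-face outside $X^\circ$ is $\pm\sigma$, where $\sigma$ is its unique poor face. Hence $H_k(X,X^\circ)$ is free on the poor faces that lie in no $(k+1)$-face. Every maximal $k$-face is poor, so $\tilde H_k(X)\cong\mathbb Z^{N_k}$.

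**Step 5: simple connectivity.** Let $k\ge2$. Fix $v\in B_1$, put $Y=X[V\setminus v]$, and let $\zeta_\alpha=\xi_{\alpha\cup v}$. By (9) with $h=1$, we may assume that $\zeta$ satisfies (G1). Write $M_\rho=M_\rho^\zeta$.

Then $M_\emptyset$ is connected, $M_x$ is connected for each vertex $x$ of $Y$, and $M_{xy}$ has a vertex for each edge $xy$ of $Y$. By definition, $M_{xy}\subseteq M_x\subseteq M_\emptyset$. The complex $X$ is the union of $Y$ and the cone $v*M_\emptyset$.

Since $M_\emptyset$ is connected, every loop in $X$ is freely homotopic to an edge loop $x_0x_1\cdots x_0$ in $Y$. Choose a vertex $u_i\in M_{x_{i-1}x_i}$ for each edge, with indices read cyclically. Replace that edge by the path $x_{i-1}u_ix_i$, across a triangle. Next replace each path $u_ix_iu_{i+1}$ by a path in $M_{x_i}$, using the cone $x_i*M_{x_i}\subseteq Y$. The resulting loop lies in $M_\emptyset$ and contracts in $v*M_\emptyset$.

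This proves (a) and completes the induction. ∎

## 5. Proof of Theorem B and its corollaries

We may assume $a<1$.

**Part 2.** Since $k\ge1$ and $d_0\ge\dots\ge d_k\ge n^a$, we have $F_k\ge d_0\ge n^a$ and $F_{k+1}=F_kd_k\le F_k^2$. In particular, $d_{k+1}\ge a\log n$. Choose $\varepsilon$ with $(1-\varepsilon)(1+\delta)>1$. Then $\mathcal E\to0$, and Proposition 6(a) applies.

**The law of $N_k$.** For parts 1 and 3 we may pass to subsequences and assume $\mu_k\to\mu\in[0,\infty]$. If $\mu=0$, then whp $N_k=0$ by (5).

Suppose $\mu>0$. Then $\lambda=d_{k+1}=O(\log n)$ and $\theta=\lambda/d_k=O(n^{-a}\log n)$. We compute the $j$th factorial moment of $N_k$, for fixed $j$.

Consider distinct $(k+1)$-sets $\sigma_1,\dots,\sigma_j$ with union $S$. By (8), a vertex outside $S$ extends at least one of them with probability $(j\lambda/n)(1-O(\theta))$. So the probability that no vertex outside $S$ extends any of them is $(1+o(1))e^{-j\lambda}$. This event is independent of $X[S]$.

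The expected number of ordered $j$-tuples of pairwise disjoint $k$-faces is $(1+o(1))(F_{k+1}/(k+1)!)^j$. Given such a tuple, the probability that a vertex of one face extends another is $O(\lambda/d_0)=o(1)$.

To count overlapping tuples, add the faces one at a time and use only the coins of sets containing a new vertex. A face with $s$ old vertices contributes a factor $O(F_{k+1}/F_s)$ to the expected count. Since $F_s\ge d_0$ for $1\le s\le k+1$, the expected number of overlapping tuples is $O(F_{k+1}^j/d_0)$.

The $j$th factorial moment is therefore $(1+o(1))\mu_k^j$. If $\mu<\infty$, the method of moments gives the Poisson limit. If $\mu=\infty$, Chebyshev's inequality gives $N_k>0$ whp. In all cases, $\mathbb P(N_k=0)\to e^{-\mu}$.

**Part 3.** If $\mu<\infty$, then
$$d_{k+1}\ge\log F_k+a\log n-O(1)\ge\Big(1+\frac a{2k}\Big)\log F_k,$$
because $F_k\le n^k$. So part 2 applies.

**Part 1.** Apply Proposition 6(b) in degree $k-1$, with $C=k+2$, to each complex $X[V\setminus S]$ with $|S|\le k+1$. Since $d_k\ge n^a$, whp all of them, including $X$, are $(k-1)$-acyclic. Assume this.

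Let $\sigma$ be a maximal $k$-face, and let $X'=X\setminus\{\sigma\}$. Apply Lemma 1 to $X'$ with $K_\tau=X'[(V\setminus\sigma)\cup\tau]$. For $|\tau|\le k$, this is the $(k-1)$-acyclic complex $X[V\setminus(\sigma\setminus\tau)]$. Hence $\partial\sigma$ bounds in $X'$. So $X$ has a $k$-cycle in which $\sigma$ has coefficient 1. That cycle is not a boundary, because $\sigma$ is maximal.

Thus whp $N_k>0$ implies $H_k(X)\ne0$. If $\mu=\infty$, then whp $N_k>0$ and $H_k(X)\neq 0$. If $\mu<\infty$, then whp $H_k(X)\cong\mathbb Z^{N_k}$ by part 3. This proves Theorem B. ∎

**Proof of Corollary C.** Here $d_s=np^s$. Since $\lambda=np^{k+1}$ is bounded away from zero, $d_k=\Omega(n^{1/(k+1)})$. Also $F_{k+1}=n^{k/2+1}\lambda^{k/2}$, so
$$\mu_k=\frac{n^{k/2+1}\lambda^{k/2}e^{-\lambda}}{(k+1)!}\longrightarrow\frac{(k/2+1)^{k/2}}{(k+1)!}\,e^{-c}.$$
Apply Theorem B. The statement about connectivity follows from the Hurewicz theorem. ∎

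**Proof of Corollary D.** Here $d_s=n^{1-\psi_s}$, so Theorem B(1) gives $(k-1)$-acyclicity. For $k\ge3$, Theorem B(2) in degree $k-1$ gives simple connectivity. If $k$ is critical, then $\mu_k\to\infty$, so whp $H_k(X)\ne0$. The Hurewicz theorem gives the remaining claims. ∎

## 6. Proof of Theorem A

In this section $X=X(n,p)$. The next lemma also follows from Newman's collapsibility results [N, §2]. We include a short direct proof, refining the argument in [K1].

**Lemma 7.** *Fix $k\ge1$. If $np^{k+1}\to0$, then whp $H_j(X)=0$ for all $j>k$, and $H_k(X)$ is free.*

*Proof.* By universal coefficients, it suffices to show that whp $H_j(X;\mathbb F)=0$ for all $j>k$ and all fields $\mathbb F$. Suppose $H_j(X;\mathbb F)\ne0$, and choose a minimal vertex set $S$ with $H_j(X[S];\mathbb F)\ne0$.

By Mayer–Vietoris and minimality, each vertex link in $X[S]$ has nonzero homology in degree $j-1$. A clique complex with this property has at least $2j$ vertices. (This standard fact follows by induction: in a minimal example, each vertex has at least $2j-2$ neighbours, and has a non-neighbour since the complex is not a cone.) Hence $S$ spans at least $(k+1)|S|$ edges.

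Split a nonbounding $j$-cycle of $X[S]$ into components, where two $j$-faces are adjacent if they share a $(j-1)$-face. Each component is a cycle. One of them is nonbounding, and by minimality it uses all of $S$. So $S$ has an ordering $v_1,v_2,\dots$ in which the first $k+1$ vertices form a clique, and each later $v_i$ is joined to a $(k+1)$-clique $Q_i$ of earlier vertices.

Call an edge *extra* if it neither lies in the initial clique nor joins some $v_i$ to $Q_i$. Put $g=\binom{k+2}2$. For $s\ge k+1$, the first $s$ vertices span exactly $(k+1)s-g$ edges that are not extra. So $S$ spans at least $g$ extra edges.

Take the least $s$ for which the first $s$ vertices span at least $g$ extra edges. Discard extra edges at $v_s$ until exactly $g$ remain in total. This gives a graph $\Gamma$ with $s$ vertices and $(k+1)s$ edges, in which every $Q_i$ with $i\le s$ is still a clique. Direct its edges from later to earlier vertices. All out-degrees are at most $k+1+g$.

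The graph $\Gamma$ can be recovered recursively from:

- its vertex set, its ordered initial clique, and its directed extra edges;
- for every other vertex $v_i$, the last vertex $u$ of $Q_i$, and the positions of $Q_i\setminus u$ in the list of out-neighbours of $u$, sorted by label.

The number of possible graphs $\Gamma$ with $s$ vertices is therefore at most
$$\binom ns\,s^s\,s^{2g}\,2^{(k+1+g)s}\le s^{2g}(An)^s,$$
where $A$ depends only on $k$. The probability that any of them occurs is at most $\sum_{s\ge1}s^{2g}(Anp^{k+1})^s=o(1)$. ∎

**Sufficiency of (1).** By Corollary C in degree $k-1\ge2$, whp $X$ is $(k-1)$-connected. By Lemma 7, whp $H_k(X)$ is free and all higher homology vanishes. Kahle [K1, Theorem 3.8] proved that whp $H_k(X;\mathbb Q)\ne0$ when $np^k\to\infty$ and $np^{k+1}\to0$, so the rank is positive.

By the Hurewicz theorem, a basis of $H_k(X)$ is represented by maps $S^k\to X$. Together they give a map $\bigvee S^k\to X$ inducing isomorphisms on all integral homology groups. Both spaces are simply connected, so this map is a homotopy equivalence by Whitehead's theorem.

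**Necessity of (1).** If (1) fails, then along a subsequence one of the following holds, with $c>0$ constant.

1. $np^k\to0$. Then whp $H_k(X)=0$, by Lemma 7 with $k-1$ in place of $k$.

2. $np^k\ge c$, and the first expression in (1) is bounded above. Then $H_{k-1}(X)\ne0$ with probability bounded away from zero, by Corollary C.

3. $np^{k+1}\ge(k+2)\log n$. Then whp $H_k(X)=0$, by Corollary C.

4. $c\le np^{k+1}\le(k+2)\log n$. We argue as in [N]. The graph of the octahedral $(k+1)$-sphere has $2k+4$ vertices and is connected and $(2k+2)$-regular. It is thus strictly balanced of density $k+1$. By Bollobás [B], its number of copies at $np^{k+1}=c$ has a Poisson limit with positive mean. By monotonicity, it occurs with probability bounded away from zero throughout this range. If a $(k+1)$-face of such a sphere is not maximal in $X$, then the copy has an additional edge, or an outside vertex is joined to $k+2$ of its vertices. The expected number of such copies is
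$$O\big((np^{k+1})^{2k+4}(p+np^{k+2})\big)=o(1).$$
So $H_{k+1}(X)\ne0$ with probability bounded away from zero.

In each case, with probability bounded away from zero, $X$ is not homotopy equivalent to a wedge of $k$-spheres. ∎
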